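\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\EH}{Erd\H{o}s--Hajnal }
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\compl}{{\mathrm{c}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\se}{\subseteq}
\newcommand{\Exp}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{Pr}}

\title{Excluding bipartite graphs and their complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The symmetric form of the \EH conjecture asks whether a graph that contains neither $H$ nor its complement as an induced subgraph must have a clique or an independent set of polynomial size. We prove this for every bipartite graph $H$. Equivalently, a hereditary class has the \EH property as soon as it omits one bipartite graph and the complement of one bipartite graph. This strengthens the theorem of Nguyen, Scott and Seymour on graphs of bounded VC-dimension, in which a split graph has to be omitted as well.
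\end{abstract}

\section{Introduction}

The largest cliques and independent sets of a typical graph have logarithmic size. The \EH conjecture predicts that forbidding a single induced subgraph raises this to a power of the number of vertices.

To be precise, call a set of vertices \emph{homogeneous} if it is a clique or an independent set, and let $\hom(G)$ be the maximum size of such a set in $G$. A graph is \emph{$H$-free} if none of its induced subgraphs is isomorphic to $H$, and similarly for a family of graphs. A class has the \emph{\EH property} if, for some $c>0$, each of its $n$-vertex members satisfies $\hom(G)\ge n^c$. Erd\H{o}s and Hajnal~\cite{eh} proposed the following.

\begin{conjecture}\label{conj:EH}
For every graph $H$, the class of $H$-free graphs has the \EH property.
\end{conjecture}

They proved the bound $2^{c\sqrt{\log n}}$, which Buci\'c, Nguyen, Scott and Seymour~\cite{bnss} improved to $2^{c\sqrt{\log n\log\log n}}$. The graphs that satisfy Conjecture~\ref{conj:EH} are closed under substitution~\cite{aps}. They include all graphs on at most five vertices~\cite{bull,c5,nss7}, an infinite family of prime graphs found in~\cite{nss4}, and, by recent work of Nguyen~\cite{nguyen} and of Huang, Zhou and Zhou~\cite{hzz}, all paths.

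More is known when the complement $H^\compl$ is forbidden together with $H$.

\begin{conjecture}\label{conj:sym}
For every graph $H$, the class of $\{H,H^\compl\}$-free graphs has the \EH property.
\end{conjecture}

Bousquet, Lagoutte and Thomass\'e~\cite{blt} proved this for paths. Choromanski, Falik, Liebenau, Patel and Pilipczuk~\cite{hooks}, whose paper is our starting point, proved it for hooks, that is, paths with a pendant edge at the third vertex. It was then extended to subdivided caterpillars~\cite{lpss}, and to all forests by Chudnovsky, Scott, Seymour and Spirkl~\cite{pure1}. These proofs all find two sets of linear size with either all or none of the edges between them. As shown in~\cite{hooks}, such sets need not exist once $H$ and $H^\compl$ both contain a cycle. Beyond this barrier, Conjecture~\ref{conj:sym} was proved for cycles of length at most seven in~\cite{c5}, and for all cycles and suitable subdivisions of arbitrary graphs by Nguyen, Scott and Seymour~\cite{nss3}.

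Forests and subdivisions have many vertices of degree at most two. Our main result makes no assumption on degrees.

\begin{theorem}\label{thm:sym}
For every bipartite graph $H$ there exists $c>0$ such that every $n$-vertex $\{H,H^\compl\}$-free graph $G$ satisfies $\hom(G)\ge n^c$.
\end{theorem}

To our knowledge this is new even when $H$ is the Heawood graph or a large square grid. Any two bipartite graphs are induced subgraphs of a third, so the theorem can also be stated for hereditary classes, that is, classes closed under taking induced subgraphs.

\begin{theorem}\label{thm:main}
Every hereditary class that omits some bipartite graph and the complement of some bipartite graph has the \EH property.
\end{theorem}

In this form, the closest earlier result is the following theorem of Nguyen, Scott and Seymour~\cite{nss6}, which settled a conjecture of Fox, Pach and Suk~\cite{fps}. The \emph{VC-dimension} of a graph is the largest size of a vertex set $D$ such that every subset of $D$ equals $N(x)\cap D$ for some vertex $x$.

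\begin{theorem}[\cite{nss6}]\label{thm:vc}
For every $k$, the class of graphs of VC-dimension at most $k$ has the \EH property.
\end{theorem}

It is well known that a hereditary class has bounded VC-dimension if and only if it omits a bipartite graph, the complement of a bipartite graph, and a split graph (a graph whose vertex set is the union of a clique and an independent set). Theorem~\ref{thm:main} says that the third exclusion is unnecessary. The classes it covers can be far larger: bounded VC-dimension allows only $2^{o(n^2)}$ graphs on $n$ vertices, whereas there are at least $2^{\lfloor n^2/4\rfloor}$ labelled split graphs. Our proof uses Theorem~\ref{thm:vc}.

Buci\'c, Fox and Pham~\cite{bfp} showed that a hereditary class with the \EH property satisfies R\"odl's theorem with polynomial bounds. We therefore also obtain the following.

\begin{corollary}
For every bipartite graph $H$ there exists $C$ such that, for all $0<\eps<1/2$, every $n$-vertex $\{H,H^\compl\}$-free graph has an induced subgraph on at least $\eps^Cn$ vertices with edge density at most $\eps$ or at least $1-\eps$.
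\end{corollary}

\paragraph{Inspiration and methods.}
A natural way to find a large independent set is to pass to a sparse set, build many independent sets inside it recursively, and unite them. The difficulty lies in the few edges of the sparse set. They look negligible at first, but they matter once the independent sets have grown large. The iterative sparsification method of~\cite{nss3,nss4,nss6} deals with such edges through the structure of the excluded graph. For bounded VC-dimension it relies on a partition into few classes of near-twins~\cite{ls,fps}. Split graphs have no such partitions.

What remains true in our classes is that a large clique and a large independent set cannot be shattered by the same vertices. We use this to construct \emph{sieves}: partitions of sparse sets into large cells, such that each independent set of a fixed size $h$ is shattered by only a small proportion of the cells. Where there are many different neighbourhoods, the shattered clique that we need comes from the Sauer--Shelah lemma. Where there are few, it comes from Theorem~\ref{thm:vc} and a replacement of near-twins in the spirit of~\cite{nss6}.

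We then follow a random vertex through a sequence of sieves. Whenever the edges of an earlier sparse set remain troublesome, we move into the neighbourhood of one of their ends. Roughly speaking, such a move passes the sieve property from independent sets of size $k$ to those of size $k-1$. Hence the moves cannot be nested more than $h$ deep, and their total cost is linear. A branching version of the process produces the homogeneous set.

\paragraph{Structure.}
Section~\ref{sec:prelims} contains notation and basic tools. In Section~\ref{sec:sparse} we show how to amplify sparsity when a bipartite graph is excluded. In Section~\ref{sec:big} we define sieves and reduce Theorem~\ref{thm:main} to two statements about them, Theorems~\ref{thm:supply} and~\ref{thm:process}. These are proved in Sections~\ref{sec:supply} and~\ref{sec:process}. Section~\ref{sec:concl} lists some questions.

\section{Preliminaries}\label{sec:prelims}

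Graphs are finite and simple, logarithms are binary, and $[k]=\{1,\dots,k\}$. We write $N[x]$ for the closed neighbourhood of a vertex $x$, and $N[D]=\bigcup_{x\in D}N[x]$. A \emph{copy} of $F$ in $X\se V(G)$ is an isomorphism from $F$ to an induced subgraph of $G[X]$.

Throughout the paper $B$ is a fixed bipartite graph with two sides of size $b\ge2$, and $\cG$ is the class of $\{B,B^\compl\}$-free graphs. This class is closed under complementation.

\medskip\noindent{\bf Restricted sets.}
A nonempty set $Z\se V(G)$ is \emph{$y$-sparse} if $|N[x]\cap Z|\le y|Z|$ for all $x\in Z$. It is \emph{$y$-restricted} if it is $y$-sparse in $G$ or in $G^\compl$. Since we use closed neighbourhoods, the greedy algorithm finds a homogeneous set of size at least $1/y$ in every $y$-restricted set $Z$. In particular $|Z|\ge1/y$. We use R\"odl's theorem in the following standard form.

\begin{theorem}[\cite{rodl}]\label{thm:rodl}
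For every $y>0$ there exists $\delta>0$ such that every $B$-free graph on $n\ge\delta^{-2}$ vertices has a $y$-restricted set of size at least $\delta n$.
\end{theorem}

\medskip\noindent{\bf Traces.}
The \emph{trace} of a vertex $x$ on a set $I$ is $N[x]\cap I$. A set $X$ \emph{shatters} $I$ if every subset of $I$ is the trace of some vertex of $X$. We need the following weak form of the Sauer--Shelah lemma~\cite{sauer,shelah}: if $m\ge2$ and a family consists of more than $m^k$ subsets of a set of size at most $m$, then there is a $k$-set $D$ such that every subset of $D$ is the intersection of $D$ with a member of the family.

Fix $r$ such that every graph on $r$ vertices has a homogeneous set of size $b$, and let $h=b2^r$. Fix $E_1,\dots,E_r\se[h]$ such that each of the $2^r$ regions of their Venn diagram has exactly $b$ elements. A \emph{code} for an ordered $h$-set $\{u_1,\dots,u_h\}$ is a sequence of vertices $x_1,\dots,x_r$ in which $x_j$ has trace $\{u_i:i\in E_j\}$. The ordering will always be arbitrary but fixed.

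\begin{lemma}\label{lem:code}
Let $G\in\cG$, and let $x_1,\dots,x_r$ be a code for an independent set $I$ of size $h$. Then no $b$ of the vertices $x_j$ form an independent set, and $x_1,\dots,x_r$ is not a code for any clique.
\end{lemma}

\begin{proof}
The vertices $x_j$ are distinct, as their traces are. They lie outside $I$, since a vertex of $I$ has a trace of size one. Suppose $b$ of them are independent, and use them as one side of $B$. Each possible neighbourhood among them occurs for at least $b$ vertices of $I$, so the other side of $B$ can be found in $I$, a contradiction.

Hence some $b$ of the $x_j$ form a clique. Suppose they are part of a code for a clique $Q$. They lie outside $Q$, since a vertex of $Q$ has trace $Q$. The same argument now gives a copy of $B^\compl$.
\end{proof}

Let $F$ be the split graph that consists of a clique of size $h$ and an independent set of size $r$ forming a code for it. The next lemma is our only use of Theorem~\ref{thm:vc}. The passage from excluding $F$ to counting its copies is the argument of Buci\'c, Fox and Pham~\cite{bfp}, which we repeat in the form we need.

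\begin{lemma}\label{lem:count}
There is an integer $d_0$ such that the following holds for all sufficiently large integers $t$. If $G\in\cG$, $X\se V(G)$ and $|X|\ge2^{d_0t}$, then $X$ contains either a $2^{-t}$-restricted set of size at least $2^{-d_0t}|X|$, or at least $2^{-d_0t}|X|^{h+r}$ copies of $F$.
\end{lemma}

\begin{proof}
First we check that the $F$-free members of $\cG$ have bounded VC-dimension. If the VC-dimension is very large, Ramsey's theorem lets us take the set $D$ in its definition to be homogeneous and still large. Choose many vertices whose neighbourhoods in $D$ have a Venn diagram with all regions large, and let $D'$ be a large homogeneous subset of them. Then every bipartite graph with sides of size at most $h$ appears between $D$ and $D'$. Depending on which of $D,D'$ are cliques, we find $B$, $B^\compl$ or $F$.

By Theorem~\ref{thm:vc} there is thus an integer $a$ such that every $F$-free graph in $\cG$ on $k^a$ vertices has a homogeneous $k$-set. Put $k=2^{2t}$, $N=k^a$, $d_0=2a(h+r+5)$ and $n=|X|$, and suppose both outcomes fail. A random $N$-subset of $X$ contains a copy of $F$ with probability at most $2^{-d_0t}N^{h+r}\le1/2$. So $X$ has at least $\frac12\binom nk/\binom Nk\ge\frac12(n/N)^k$ homogeneous $k$-sets.

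For an upper bound we use the Kleitman--Winston lemma~\cite{kw}, as stated in~\cite{bfp}: if $\ell\le k$, $(1-\eps)^\ell n\le u$, and every set $U$ of at least $u$ vertices induces maximum degree at least $\eps|U|-1$, then there are at most $\binom n\ell\binom u{k-\ell}$ independent $k$-sets. For large $t$ it applies to $G[X]$ and to its complement, with $\eps=2^{-t}$, $\ell=k/2$ and $u=\lceil n/N^4\rceil\le2n/N^4$. So $X$ has at most $2n^k(2/N^4)^{k/2}<\frac12(n/N)^k$ homogeneous $k$-sets, a contradiction.
\end{proof}

\section{Sparse graphs without a bipartite graph}\label{sec:sparse}

In this section we show that if all large sets contain large $y$-restricted subsets, then there is also a large $y^K$-restricted set, for any constant $K$. We begin with a configuration that forces a copy of $B$. Let $p=b^3+b$.

\begin{lemma}\label{lem:grid}
There is an integer $L$ with the following property. Suppose $G$ has an independent set $W$ of distinct vertices $w_{i,l}$ $(i\in[p],\ l\in[L])$, and vertices $a_q$ $(q\in[L]^p)$, such that
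\begin{enumerate}
\item the trace of $a_q$ on $W$ is $\{w_{1,q_1},\dots,w_{p,q_p}\}$; and
\item $a_q$ and $a_{q'}$ are nonadjacent whenever $q$ and $q'$ differ in every coordinate.
\end{enumerate}
Then $G$ contains a copy of $B$.
\end{lemma}

\begin{proof}
The vertices $a_q$ are distinct and lie outside $W$. Colour each product of $p$ two-element subsets of $[L]$ by the graph induced on its corners, regarded as a graph on $\{0,1\}^p$. If $L$ is large, the product Ramsey theorem~\cite{grs} gives $2b+1$ values in each coordinate on which this colouring is constant. Discard the largest value in each coordinate and rename the others $1,\dots,2b$. For $q,q'\in[2b]^p$, the adjacency of $a_q$ and $a_{q'}$ now depends only on the vector in $\{-,0,+\}^p$ of signs of $q'-q$. Call a sign vector \emph{adjacent} if it gives an edge. Its \emph{support} is the set of coordinates where it is not $+$. By the second hypothesis, adjacent vectors have nonempty supports. Let $V_1,V_2$ be the sides of $B$.

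Suppose first that there are $b^2$ adjacent vectors with pairwise disjoint supports. Assign a different one, $\sigma_e$, to each edge $e$ of $B$. We define a point $q^x\in[2b]^p$ for each $x\in V(B)$, one coordinate at a time. In coordinate $i$, give the values $1,\dots,b$ to $V_1$ and $b+1,\dots,2b$ to $V_2$, bijectively. If $i$ lies in the support of $\sigma_e$, where $e=xx'$ with $x\in V_1$, do this so that $x$ gets $b$ and $x'$ gets $b+1$; then swap these two values if $\sigma_e(i)=-$, and make both equal to $b$ if $\sigma_e(i)=0$. In either case, every other edge still has sign $+$ in this coordinate. So for each edge $e=xx'$ with $x\in V_1$, the sign vector of $q^{x'}-q^x$ is $\sigma_e$. The points of two nonadjacent vertices differ in every coordinate. Hence the vertices $a_{q^x}$ induce $B$.

Otherwise, take a maximal family of adjacent vectors with pairwise disjoint supports of size at most $b$. These supports cover at most $b^3$ coordinates. Choose $b$ other coordinates and identify them with $V_2$. By maximality, no adjacent vector has its support inside $V_2$. Identify $V_1$ with $[b]$. For $x\in V_1$, let $q^x_i=b+1$ if $i\in V_2$ is a neighbour of $x$, and $q^x_i=x$ in all other coordinates. For $x<x'$ the sign vector of $q^{x'}-q^x$ has its support inside $V_2$, so the vertices $a_{q^x}$ are independent. Together with the vertices $w_{i,b+1}$ $(i\in V_2)$ they induce $B$.
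\end{proof}

Sparse pairs of sets in $B$-free graphs were studied in~\cite{pure3}. The next lemma finds polynomially many sets that are pairwise as sparse as we wish.

\begin{lemma}\label{lem:blocks}
There are $\kappa,y_0>0$ such that the following holds whenever $0<\eps\le y\le y_0$. Every $y$-sparse set $Z$ in a $B$-free graph contains disjoint sets $A_1,\dots,A_k$ with $k\ge y^{-\kappa}$, each of size at least $\eps^{p+2}|Z|$, such that for $i<j$ every vertex of $A_j$ has at most $\eps|A_i|$ neighbours in $A_i$.
\end{lemma}

\begin{proof}
Let $\kappa=1/(4pL^p)$ and $\gamma=y^{2\kappa}$, and let $y_0$ be small. Say that $w$ \emph{sees} $A$ if $|N[w]\cap A|>\eps|A|$. Start with $U=Z$. While some $A\se U$ with $\eps^{p+2}|Z|\le|A|\le y|Z|$ is seen by fewer than $\gamma|Z|$ vertices of $U$, record $A$, and delete from $U$ both $A$ and the vertices that see it. Each round deletes at most $2\gamma|Z|$ vertices. If $\lfloor1/(4\gamma)\rfloor\ge y^{-\kappa}$ rounds are possible, we are done. So assume that the procedure stops with $|U|\ge|Z|/2$.

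Let $U'\se U$ with $|U'|\ge|U|/2$. Choose $A_0\se U'$ of size $\lfloor y|Z|\rfloor\ge\eps^2|Z|$. For $i=1,\dots,p$ in turn, choose $w_i\in U$ that sees $A_0\cap N[w_1]\cap\dots\cap N[w_{i-1}]$. There are at least $\gamma|U|$ choices each time. So for at least $\gamma^p|U|^p$ tuples in $U^p$, the set $\bigcap_iN[w_i]$ meets $U'$.

Let $f$ be a maximal partial function from $U^p$ to $U$ such that $f(w_1,\dots,w_p)\in\bigcap_iN[w_i]$ and no value is taken more than $2|U|^{p-1}$ times. At most half of the vertices reach this limit. Applying the previous paragraph to the others, we see from maximality that the domain of $f$ has density at least $\gamma^p$.

Choose the vertices $w_{i,l}\in U$ independently and uniformly, and let $a_q=f(w_{1,q_1},\dots,w_{p,q_p})$ where this is defined. By Jensen's inequality, applied once in each coordinate, all the $a_q$ are defined with probability at least $\gamma^{pL^p}=\sqrt y$. Consider a pair that consists of two of the $w_{i,l}$, or of $a_q$ and $w_{i,l}$ with $l\ne q_i$, or of $a_q$ and $a_{q'}$ with $q,q'$ different in every coordinate. Its members are independent random variables, and each equals any given vertex with probability at most $2/|U|$. So they are equal or adjacent with probability at most $4y$. There are boundedly many such pairs, so for small $y_0$ the hypotheses of Lemma~\ref{lem:grid} hold with positive probability. This is a contradiction.
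\end{proof}

We combine these sets by the familiar two-parameter recursion, as in~\cite{fs}.

\begin{lemma}\label{lem:amplify}
For all $K,Q\ge1$ there exists $P_1$ with the following property. Let $G\in\cG$, let $X\se V(G)$ be nonempty, and let $0<y\le\min\{y_0,1/2\}$. Then there is $X'\se X$ with $|X'|\ge y^{P_1}|X|$ such that either
\begin{itemize}
\item[$(a)$] $X'$ is $y^K$-restricted; or
\item[$(b)$] $X'$ has no $y$-restricted subset of size at least $y^Q|X'|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $k=\lceil y^{-\kappa}\rceil$. We show by induction on $f+g$ that, for all integers $f,g\ge0$, there is $P=P(f,g)$, independent of $G$, $X$ and $y$, such that $X$ contains one of the following, with all sets of size at least $y^P|X|$:
\begin{itemize}
\item a set satisfying $(b)$;
\item $k^f$ disjoint sets with density of edges at most $y^{K+3}$ between any two;
\item $k^g$ disjoint sets with density of non-edges at most $y^{K+3}$ between any two.
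\end{itemize}
If $fg=0$, take $X$ itself. Otherwise, unless $X$ satisfies $(b)$, it has a $y$-restricted subset $Z$ of size at least $y^Q|X|$. By symmetry assume that $Z$ is sparse in $G$. Let $P'=P(f-1,g)$, apply Lemma~\ref{lem:blocks} with $\eps=y^{K+3+P'}$, and apply the induction hypothesis inside each of $A_1,\dots,A_k$. If the first or third outcome occurs for some $A_i$, we are done. Otherwise the $k^f$ sets obtained give the second outcome, by the choice of $\eps$. They have size at least $y^{P'+Q}\eps^{p+2}|X|$, which completes the induction.

Now take $f=g=\lceil(K+3)/\kappa\rceil$ and $P_1=P(f,g)$. By symmetry we may assume the second outcome. Shrink the sets at random to the size of the smallest one, and let $D$ be their union. For some choice, the average of $|N[x]\cap D|$ over $x\in D$ is at most $(k^{-f}+y^{K+3})|D|\le2y^{K+3}|D|$. The vertices with at most twice the average make up at least half of $D$, and they form a set satisfying $(a)$.
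\end{proof}

\section{Sieves give the \EH property}\label{sec:big}

We now state the two technical results from which the main theorem follows.

\begin{definition}
An \emph{$(h,\lambda)$-sieve of length $t$} in $G$, where $t$ is a positive integer, consists of a nonempty set $Y\se V(G)$, called its \emph{base}, a partition of $Y$ into \emph{parts}, and a partition of each part into \emph{cells}, such that
\begin{description}
\item[(S1)] every part is $2^{-\lambda t}$-sparse in $G$; and
\item[(S2)] for every independent set $I$ of size $h$ in $G$, the cells that shatter $I$ have at most $2^{-t}|Y|$ vertices in total.
\end{description}
\end{definition}

Note that (S2) concerns all independent $h$-sets of $G$, and that a trace counts even if only one vertex of a cell has it. This is what allows a short sieve to control edges of much smaller density than $2^{-t}$.

Given $d$, call a nonempty set $X\se V(G)$ \emph{$s$-rich} if for every integer $t\ge s$ it has no $2^{-t}$-restricted subset of size at least $2^{-dt}|X|$. We would like to find a sieve of length $t$ at the price of a factor $2^{O(t)}$ in size. The next definition allows an extra factor $2^{O(s)}$ in an $s$-rich set. Its last condition lets us charge this factor to the preceding sieve.

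\begin{definition}\label{def:sievable}
A graph $G$ is \emph{$(h,\lambda,t_0,d,C)$-sievable} if for every integer $s\ge t_0$ and every $s$-rich set $X$ with $|X|\ge2^{Cs}$, there is an $(h,\lambda)$-sieve in $G$ or in $G^\compl$, of some length $t\ge t_0$ and with base $Y\se X$, such that
\begin{itemize}
\item[$(a)$] $|Y|\ge2^{-C(s+t)}|X|$;
\item[$(b)$] every cell has size at least $2^{-Ct}|Y|$; and
\item[$(c)$] every nonempty $X'\se Y$ is $\bigl(Ct+\log(|Y|/|X'|)\bigr)$-rich.
\end{itemize}
\end{definition}

All five parameters are positive integers.

\begin{theorem}\label{thm:supply}
Let $h$ be as in Section~\ref{sec:prelims}. For every $\lambda$ and all sufficiently large $t_0$, there are $d$ and $C$ such that every graph in $\cG$ is $(h,\lambda,t_0,d,C)$-sievable.
\end{theorem}

\begin{theorem}\label{thm:process}
For every $h$ there exists $\lambda$ such that, for all sufficiently large $t_0$ and all $d$ and $C$, the class of $(h,\lambda,t_0,d,C)$-sievable graphs has the \EH property.
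\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:sym} and~\ref{thm:main}]
Suppose a hereditary class omits $H_1$ and $H_2^\compl$, where $H_1,H_2$ are bipartite. Choose $B$ to contain both $H_1$ and $H_2$ as induced subgraphs, so that the class is contained in $\cG$. Take $h$ from Section~\ref{sec:prelims}, $\lambda$ from Theorem~\ref{thm:process}, and $t_0$ large enough for both theorems. Together they show that $\cG$ has the \EH property.
\end{proof}

\section{Proof of Theorem~\ref{thm:supply}}\label{sec:supply}

Fix $h'\ge h$ such that every graph on $h'$ vertices has a homogeneous $h$-set. With $d_0$ from Lemma~\ref{lem:count}, let
\[
d=d_0+3\qquad\text{and}\qquad K=2d(h'+6)+\lambda+1 .
\]
We assume that $t_0$ is large in terms of $B$ and $\lambda$.

\subsection{Constructing one sieve}

A sieve arises whenever a set is a union of very sparse sets, but has no large subset that is even moderately restricted.

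\begin{lemma}\label{lem:core}
Let $G\in\cG$, let $t\ge t_0$ be an integer, and let $U$ be a nonempty disjoint union of $2^{-Kt}$-sparse sets, each of size at least $z$. Suppose $U$ has no $2^{-t}$-restricted subset of size at least $2^{-(d_0+2)t}|U|$. Then $G$ has an $(h,\lambda)$-sieve of length $t$ with base $Y\se U$, such that $|Y|\ge|U|/2$ and every cell has size at least $2^{-Kt}z$.
\end{lemma}

\begin{proof}
Let $\eps=2^{-dt}$, $m=\eps^{-2}$ and $\beta=m^{-h'-3}$. Call two vertices \emph{close} if their traces on $U$ differ in at most $\eps|U|$ elements. We treat each of the given sparse sets $Z$ separately.

Choosing at random, we find $w_1,\dots,w_m\in U$ such that at most $(1-\eps)^m|Z|^2\le e^{-1/\eps}|Z|^2$ ordered pairs of vertices of $Z$ have the same trace on $W=\{w_1,\dots,w_m\}$ without being close.

For every independent $h$-set $I\se W$, some subset of $I$ is the trace of at most $r2^{-Kt}|Z|$ vertices of $Z$. Indeed, otherwise we could greedily choose an independent code for $I$ in $Z$, contrary to Lemma~\ref{lem:code}. For each $I$, delete the vertices with one such trace. The remaining set $Z_1$ shatters no independent $h$-subset of $W$, and $|Z_1|\ge(1-m^hr2^{-Kt})|Z|\ge0.9|Z|$.

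Now refine $Z_1$ in $m$ rounds. In round $j$, split each class of size more than $\beta|Z|$ according to membership in $N[w_j]$, and leave the other classes alone. Call a final class \emph{big} if its size is more than $\beta|Z|$, and \emph{small} otherwise. There are at most $2m/\beta$ small classes. Delete those of size less than $\beta m^{-3}|Z|$, losing at most $2m^{-2}|Z|$ vertices. The others are the \emph{small cells}.

All vertices of a big class $A$ have the same trace on $W$. So some $x_A\in A$ is close to all but at most
\[
e^{-1/\eps}|Z|^2/|A|\le e^{-1/\eps}\beta^{-2}|A|\le|A|/10
\]
of them. The vertices of $A$ that are close to $x_A$ form a \emph{big cell}.

The union of the cells in $Z$ is a part of our sieve. It has size at least $|Z|/2$, so (S1) holds and $|Y|\ge|U|/2$. Every cell has size at least $\beta m^{-3}|Z|\ge2^{-Kt}z$. To verify (S2), fix an independent $h$-set $I$ in $G$.

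Suppose more than $m^{h'+1}$ small cells in one set $Z$ shatter $I$. Then more than $m^{h'}$ of them were created in the same round $j$. The trace on $\{w_1,\dots,w_j\}$ is constant on each of these cells, and is different for different cells. By the Sauer--Shelah lemma there is an $h'$-set $D\se W$, each of whose subsets is the common trace on $D$ of one of these cells. As $Z_1$ shatters $D$, the set $D$ contains no independent $h$-set, so it contains a clique $Q$ of size $h$. We can prescribe the trace of a vertex on $Q$ by choosing its cell, and then its trace on $I$ by choosing within the cell. So $I$ and $Q$ have a common code, contrary to Lemma~\ref{lem:code}. Summing over $Z$, the small cells that shatter $I$ have at most $m^{h'+1}\beta|U|=m^{-2}|U|$ vertices.

Let $X$ be the union of all the big cells that shatter $I$, and suppose $|X|\ge2^{-2t}|U|$. Since $|U|\ge2^{Kt}$, Lemma~\ref{lem:count} applies to $X$, and its first outcome is excluded by hypothesis. So a uniformly random map $\varphi\colon V(F)\to X$ is a copy of $F$ with probability at least $2^{-d_0t}$. Let $Q$ be the image of the clique of $F$, and let $x_1,\dots,x_r$ be the image of its code. Choose $x_j'$ in the cell of $x_j$, depending only on $j$ and that cell, so that $x_1',\dots,x_r'$ is a code for $I$. The traces of $x_j$ and $x_j'$ on $U$ differ in at most $2\eps|U|\le2^{2t+1}\eps|X|$ elements. So the probability that their traces on $Q$ differ for some $j$ is at most $rh2^{2t+1}\eps<2^{-d_0t}$. Hence for some $\varphi$ the set $Q$ is a clique and $x_1',\dots,x_r'$ is a code for it. This again contradicts Lemma~\ref{lem:code}.

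Altogether, the cells that shatter $I$ have at most $(m^{-2}+2^{-2t})|U|\le2^{-t}|Y|$ vertices.
\end{proof}

\subsection{Finding the right length}

Let $P_1$ be given by Lemma~\ref{lem:amplify} with $2K$ and $4Kd$ in place of $K$ and $Q$. Let $\delta$ be given by Theorem~\ref{thm:rodl} with $y=2^{-2Kt_0}$. Choose an integer $P\ge2K(d+1)+P_1+1$ with $2^P\ge2/\delta$, and let $C=4P$. We verify Definition~\ref{def:sievable} for $G\in\cG$ by induction on $s$.

Let $X$ be $s$-rich with $|X|\ge2^{Cs}$. For $t=|X|,|X|-1,\dots,s$ in this order, remove $2^{-Kt}$-restricted sets of size at least $2^{-Pt}|X|$ from what is left of $X$, for as long as possible. Let $U_t$ be the union of the sets removed at stage $t$.

\medskip\noindent{\bf Case 1: $|U_t|\ge2^{1-t}|X|$ for some $t$.}
After passing to $G^\compl$ if necessary, the sets of stage $t$ that are sparse in $G$ have a union $U$ of size at least $2^{-t}|X|$. Since $X$ is $s$-rich, $t\ge s$ and $d=d_0+3$, Lemma~\ref{lem:core} applies to $U$. It gives a sieve with $|Y|\ge2^{-t-1}|X|$ and with cells of size at least $2^{-(K+P)t}|X|$. So $(a)$ and $(b)$ hold.

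For $(c)$, let $X'\se Y$ be nonempty, let $D=\log(|Y|/|X'|)$, and let $T\ge Ct+D$ be an integer. Put $u=\lfloor T/K\rfloor$, so that $u>t$ and $2Ku\ge T$. A $2^{-T}$-restricted subset of $X'$ of size at least $2^{-dT}|X'|$ would be $2^{-Ku}$-restricted, and would have size at least
\[
2^{-dT-D-t-1}|X|\ge2^{-(d+1)T}|X|\ge2^{-Pu}|X| .
\]
But $Y$ was still present at the end of stage $u$, so it has no such subset.

\medskip\noindent{\bf Case 2: $|U_t|<2^{1-t}|X|$ for all $t$.}
Then the set $X_1$ left at the end has size at least $|X|/2$, and
\begin{equation}\label{eq:clean}
\text{for every integer $u\ge s$, $X_1$ has no $2^{-Ku}$-restricted subset of size at least $2^{-Pu}|X|$.}
\end{equation}
If $s\le2t_0$, this contradicts Theorem~\ref{thm:rodl}. So $s'=\lceil s/2\rceil$ satisfies $t_0\le s'\le3s/4$. Apply Lemma~\ref{lem:amplify} to $X_1$ with $y=2^{-s'}$. By~\eqref{eq:clean} with $u=s$, its first outcome is impossible. We obtain $X_2\se X_1$ with $|X_2|\ge2^{-(P_1+1)s}|X|$ that has no $2^{-s'}$-restricted subset of size at least $2^{-2Kds}|X_2|$.

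We claim that $X_2$ is $s'$-rich. Suppose it has a $2^{-T}$-restricted subset of size at least $2^{-dT}|X_2|$, where $T\ge s'$. By the choice of $X_2$ we have $T>2Ks$. Put $u=\lfloor T/K\rfloor\ge s$. The subset is $2^{-Ku}$-restricted and has size at least $2^{-(2Kd+P_1+1)u}|X|$, contrary to~\eqref{eq:clean}.

Finally, $|X_2|\ge2^{-Cs/4}|X|\ge2^{-C(s-s')}|X|\ge2^{Cs'}$. So the induction hypothesis gives a sieve for $X_2$ and $s'$, and this sieve also satisfies $(a)$--$(c)$ for $X$ and $s$. This proves Theorem~\ref{thm:supply}.\qed

\section{Proof of Theorem~\ref{thm:process}}\label{sec:process}

This section uses no forbidden subgraph. Given $h$, set
\[
M=20h,\quad \Lambda=10M^2+1,\quad \lambda=\Lambda M,\quad \eta_k=(200M)^{-k},\quad \eta=\eta_h,\quad \theta=\frac{\eta}{20M},
\]
and let $t_0$ be large in terms of $h$. Let $G$ be an $(h,\lambda,t_0,d,C)$-sievable graph on $n\ge2$ vertices. Put $s^*=\lfloor\log\hom(G)\rfloor+t_0$. There is no $2^{-t}$-restricted set with $t\ge s^*$, so every nonempty set is $s^*$-rich.

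\subsection{A random process}

Choose $v\in V(G)$ uniformly at random, without revealing it. We maintain a \emph{current set} $X$ containing $v$, initially $V(G)$. In each \emph{step} we partition $X$, using only the history so far and fresh randomness, and replace $X$ by the class that contains $v$. So, given the history, $v$ is uniform in $X$. Consequently, for each vertex $w$, the quantity
\[
\mu(w)=|N[w]\cap X|/|X|
\]
is a martingale. The \emph{cost} of a step from $X$ to $X'$ is $\log(|X|/|X'|)$. To \emph{try} a set $A\se X$ means to make the step with classes $A$ and $X\setminus A$. The try is a \emph{hit} if $v\in A$ and a \emph{miss} otherwise.

\medskip\noindent{\bf Searching for a sieve.}
If $|X|<2^{Cs^*}$, or if $n$ sieves have already been entered, we make a \emph{final step} that partitions $X$ into singletons, and stop. Otherwise let $s=s^*$ if no sieve has been entered yet, and
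\[
s=\min\bigl\{s^*,\ \lceil Ct'+\log(|Y'|/|X|)\rceil\bigr\}
\]
if the last sieve entered had length $t'$ and base $Y'$. Then $X$ is $s$-rich, by Definition~\ref{def:sievable}$(c)$. Take a sieve as in that definition and try its base. After a miss, search again. After a hit we have \emph{entered} the sieve. We then step to the part containing $v$, step to the cell containing $v$, perform the tests described below, and search again.

The sieves in $G$ and those in $G^\compl$ are handled by two separate sets of records and tests. We describe those for $G$. The ones for $G^\compl$ are identical, with all neighbourhoods taken in $G^\compl$.

\medskip\noindent{\bf The clock.}
Number the sieves in $G$ that we enter $1,2,\dots$. Let $\ell_i$ be the length of sieve $i$, and let $Z_i$ be its part containing $v$. Put $s_i=\ell_1+\dots+\ell_i$ and $s_0=0$. We say that sieve $i$ \emph{occupies} the interval $(s_{i-1},s_i]$. If $j\ge i$ is the latest of these sieves entered, the \emph{age} of $i$ is $s_j-s_{i-1}$. A vertex $w\in Z_i$ is \emph{light for $i$} if
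\[
\mu(w)\le2^{-M\cdot(\text{age of }i)}
\]
has held at every moment from the step into $Z_i$ up to the present.

Some sieves will be marked as \emph{abandoned}. The first rule for this is the following.
\begin{description}
\item[(A)] On entering sieve $j$, abandon every $i<j$ with $s_{j-1}-s_{i-1}\le\ell_j/M$.
\end{description}

\medskip\noindent{\bf Tests.}
A \emph{window} is an interval $J=(a-T,a]$, where $T\ge t_0$ is a power of two and $a$ is a positive multiple of $T$. Sieve $i$ is \emph{due at $J$} if
\[
\ell_i\le T/M\qquad\text{and}\qquad a-4T<s_i\le a-3T .
\]
Thus, for each power of two $T\ge M\ell_i$, sieve $i$ is due at exactly one window of length $T$, and the right ends of these windows increase with $T$.

After stepping into a cell of sieve $j$, we go through the windows $J$ with $s_{j-1}<a\le s_j$, in order of nondecreasing length. For each $J$ we go through the sieves $i$ due at $J$, in \emph{decreasing} order of $i$. If $i$ has not been abandoned when its turn comes, we \emph{test $i$ at $J$} as follows.
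\begin{description}
\item[(T1)] Let $W_0$ be the set of vertices now light for $i$. Try the set
\[
X_{\mathrm{bad}}=\{x\in X:|N[x]\cap W_0|>2^{-T}|Z_i|\}.
\]
After a hit, abandon $i$ and end the test. After a miss, go to (T2).
\item[(T2)] Call $w$ \emph{unsettled} if it is now light for $i$ and $\mu(w)>2^{-\Lambda T}$. If fewer than $2^{-\eta T}|Z_i|$ vertices are unsettled, the test ends and is \emph{passed}. Otherwise choose an unsettled $w$ uniformly at random, and try a subset of $N[w]\cap X$ of size exactly $\lceil2^{-\Lambda T}|X|\rceil$. After a miss, repeat (T2). After a hit, abandon every $i'$ due at $J$ with $s_i-T/M<s_{i'}\le s_i$, including $i$, and end the test.
\end{description}
A hit in (T2) is called a \emph{cut}, with \emph{window} $J$, \emph{length} $T$, \emph{source} $i$ and \emph{pivot} $w$.

The process is finite, since at most $n$ sieves are entered and each miss in a search or in (T2) shrinks $X$. We record three properties of a test of $i$ at $J$.
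\begin{description}
\item[(P1)] The try in (T1) is a hit with probability at most $2^{-T}$.

Indeed, the age of $i$ is at least $3T$, so $\mu(w)\le2^{-2T}$ for all $w\in W_0$. Now count the pairs $(x,w)\in X\times W_0$ with $x\in N[w]$.
\item[(P2)] Given the history up to the end of (T1), the probability that the test ends in a cut with a specified pivot is at most $2^{\eta T}/|Z_i|$.

Indeed, in each round of (T2) the chance of a hit does not depend on $w$. So, conditional on a hit in that round, the pivot is uniform in a set of size at least $2^{-\eta T}|Z_i|$.
\item[(P3)] Every sieve whose interval meets $J$ has its interval inside $J^*=(a-T-5MT,\,a+5MT]$.

Indeed, such a sieve $j$ has already been entered and has $s_{j-1}-s_{i-1}<5T$. Since (A) did not abandon $i$, we have $\ell_j<5MT$.
\end{description}

Let $S$ be the total length of the sieves in $G$ that are entered, and $S^\compl$ the corresponding total for $G^\compl$. By symmetry, everything we prove about $S$ also holds for $S^\compl$.

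\subsection{Cuts are rarely nested deeply}

Every cut has a \emph{depth}, a positive integer defined recursively. For $k\ge1$, a cut with window $J$ has depth at least $k+1$ if and only if at least half of $J$ is covered by windows $J'\se J$ of earlier cuts of depth at least $k$. Here $J'=J$ is allowed.

A vertex $u$ \emph{avoids} a cut of length $T$ and source $i$ if $|N[u]\cap Z_i|\le2^{-T}|Z_i|$. The order of the tests was chosen to make the following true.

\begin{claim}\label{cl:avoid}
When $i$ is tested at $J$, every vertex of $W_0$ avoids all earlier cuts whose windows are contained in $J$.
\end{claim}

\begin{proof}
Let $J=(a-T,a]$, and consider such a cut, with length $T'$ and source $i'$. If $T'=T$, then $i'$ was tested at $J$ before $i$ and the cut did not abandon $i$, so $s_{i'}-s_i\ge T/M$. If $T'\le T/2$, then $s_{i'}>a-T-3T'\ge s_i+T/2$. In both cases, at the moment when the current set became $Z_{i'}$, the age of $i$ was at least $T/M$. So a vertex $w$ that is still light for $i$ had $\mu(w)\le2^{-T}\le2^{-T'}$ at that moment.
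\end{proof}

For a window $J$, let $\rho_J$ be the moment of entering the first sieve whose interval meets $J$, if there is one. For a set $I$ of vertices, let $\cE_k(J,I)$ be the event that there is a cut with window $J$ and depth at least $k$ such that
\begin{itemize}
\item the current set just after this cut shatters $I$; and
\item all vertices of $I$ avoid this cut, and all earlier cuts whose windows are contained in $J$.
\end{itemize}

\begin{claim}\label{cl:deep}
Let $1\le k\le h$, let $J$ be a window of length $T$, and let $I$ be an independent set of size $h-k$. Conditional on any history up to $\rho_J$, the event $\cE_k(J,I)$ has probability at most $2^{-\eta_kT}$.
\end{claim}

\begin{proof}
We use induction on $k$. At most $T$ sieves are due at $J$, and their sets $Z_i$ are known at time $\rho_J$. Fix one of them, $i$. We bound the probability that $\cE_k(J,I)$ is witnessed by a cut with source $i$. We may assume that $|N[I]\cap Z_i|\le h2^{-T}|Z_i|$, since otherwise this is impossible.

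For $w\in Z_i\setminus N[I]$, the set $I_w=I\cup\{w\}$ is independent and has size $h-k+1$. Let $\cE_w$ be the event that $i$ is tested at $J$, that (T1) is a miss, and that the following hold at the end of (T1):
\begin{itemize}
\item the current set shatters $I_w$;
\item all vertices of $I_w$ avoid all earlier cuts whose windows are contained in $J$;
\item if $k\ge2$, at least half of $J$ is covered by windows $J'\se J$ of earlier cuts of depth at least $k-1$.
\end{itemize}
We first show that
\begin{equation}\label{eq:Ew}
\Prob(\cE_w)\le2^{2T/t_0-3\eta_kT}.
\end{equation}
Note that if the current set shatters $I_w$, then so did all earlier current sets.

Suppose $k=1$. On $\cE_w$, in every sieve whose interval meets $J$, the cell containing $v$ shatters the independent $h$-set $I_w$. By (S2), for a sieve of length $\ell$ this has probability at most $2^{-\ell}$, given the history up to entering it. So the product, over those of these sieves passed so far, of $2^\ell$ times the indicator that the cell shatters $I_w$ is a supermartingale with initial value $1$. On $\cE_w$ it reaches at least $2^T$. Hence $\Prob(\cE_w)\le2^{-T}$.

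Suppose $k\ge2$. On $\cE_w$, at least half of $J$ is covered by windows $J'\se J$ for which $\cE_{k-1}(J',I_w)$ holds. Apply Vitali's covering lemma to the intervals $(J')^*$, which have length at most $11M|J'|$. It gives windows $J_1,\dots,J_q$ among them, listed from left to right, such that $J_1^*,\dots,J_q^*$ are disjoint and
\[
|J_1|+\dots+|J_q|\ge\frac{T}{66M}.
\]
There are at most $2T/t_0$ windows inside $J$, and so at most $2^{2T/t_0}$ such families. Fix one. If $\cE_{k-1}(J_f,I_w)$ occurs, then by (P3) the sieve that occupies the right end of $J_f$ does not meet $J_{f+1}$, so the event occurs before $\rho_{J_{f+1}}$. Also $\rho_{J_1}$ is not earlier than $\rho_J$. We may therefore apply the induction hypothesis successively to $J_1,\dots,J_q$. All $q$ events occur with probability at most $2^{-\eta_{k-1}T/(66M)}\le2^{-3\eta_kT}$. This proves~\eqref{eq:Ew}.

Now let $X^\circ$ be the current set after a miss in (T1). If $X^\circ$ does not shatter $I$, this test cannot witness $\cE_k(J,I)$. Otherwise fix $D\se X^\circ$ of size at most $2^h$ that shatters $I$. Since $D\cap X_{\mathrm{bad}}=\emptyset$, at most $(h+2^h)2^{-T}|Z_i|$ vertices of $W_0$ lie in $N[I]\cup N[D]$.

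Suppose the test ends in a cut that witnesses $\cE_k(J,I)$, with pivot $w\notin N[I]\cup N[D]$. Then $I$ is shattered both by a subset of $X^\circ\cap N[w]$ and by $D\se X^\circ\setminus N[w]$. So $X^\circ$ shatters $I_w$. Every pivot lies in $W_0$, so Claim~\ref{cl:avoid} and the definition of depth show that $\cE_w$ holds. This event is determined by the end of (T1). By (P2) and~\eqref{eq:Ew}, summing over pivots and then over $i$, we get
\[
\Prob\bigl(\cE_k(J,I)\bigr)\le T\,2^{\eta T}\Bigl((h+2^h)2^{-T}+2^{2T/t_0-3\eta_kT}\Bigr)\le2^{-\eta_kT},
\]
because $\eta\le\eta_k$, $T\ge t_0$, and $t_0$ is large.
\end{proof}

\begin{claim}\label{cl:total}
The expected total length of the cuts is at most $2h\,\Exp S$. The expected total length of the abandoned sieves is at most $\frac12\Exp S$.
\end{claim}

\begin{proof}
We use the usual packing argument for dyadic intervals. Fix $k<h$ and consider the cuts of depth exactly $k$. Their windows lie in $(0,S]$, and are distinct by the definition of depth. All cuts whose windows lie strictly inside $J$ precede those with window $J$. So, within each window of this family, the smaller windows of the family cover less than half. Any two windows are nested or disjoint, so the family has total length at most $S+S/2+S/4+\dots=2S$.

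For cuts of depth at least $h$, apply Claim~\ref{cl:deep} with $k=h$ and $I=\emptyset$. A window of length $T$ carries at most $T$ cuts, and $\rho_J$ exists for at most $S$ windows of each length. So these cuts have expected total length at most $\sum_{T\ge t_0}T^22^{-\eta T}\,\Exp S\le\Exp S$. This proves the first statement.

On entering sieve $j$, rule (A) abandons sieves of total length at most $\ell_j/M$. The sieves abandoned by a cut of length $T$ lie in an interval of length $2T/M$. By (P1), given the history up to entering a sieve, it is later abandoned in (T1) with probability at most $\sum_{T\ge t_0}2^{-T}\le1/10$. So the expected abandoned length is at most $(1/M+4h/M+1/10)\,\Exp S\le\frac12\Exp S$.
\end{proof}

\subsection{The sieves account for the cost}

In the next claim, the implied constants depend only on $h$ and $C$.

\begin{claim}\label{cl:cost}
$\log n=O(s^*+\Exp S+\Exp S^\compl)$.
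\end{claim}

\begin{proof}
Let $\Gamma_1$ be the total cost of the steps that enter a sieve, and $\Gamma_2$ the total cost of all other steps before the final one. Just before the final step, either $|X|<2^{Cs^*}$ or $S+S^\compl\ge n$. Hence
\[
\log n\le Cs^*+\Gamma_1+\Gamma_2+S+S^\compl .
\]
Entering a sieve of length $t$ costs at most $C(s+t)$. For the first sieve, $s=s^*$. For each later one, $s$ is at most $Ct'+1$ plus the cost of the steps made since the previous sieve, of length $t'$, was entered. So $\Gamma_1=O(s^*+S+S^\compl+\Gamma_2)$.

It remains to bound $\Exp\Gamma_2$. Moving from the base of a sieve of length $t$ to a cell costs at most $Ct$. A cut of length $T$ costs at most $\Lambda T$. By (P1), hits in (T1) contribute an expected cost of at most $\sum_{T\ge t_0}T2^{-T}\le1$ for each sieve. Finally, if a try is a hit with probability $x$, then its miss contributes expected cost $(1-x)\log\frac1{1-x}\le2x$. So the expected cost of all misses is at most twice the expected number of hits. Each hit enters or abandons a sieve, so there are at most $2(S+S^\compl)$ hits. By Claim~\ref{cl:total}, $\Exp\Gamma_2=O(\Exp S+\Exp S^\compl)$.
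\end{proof}

\subsection{Most vertices stay light}

Fix a history up to the step into $Z_i$. Say that $w\in Z_i$ \emph{escapes} at the first moment when it is not light for $i$, provided that $i$ has not been abandoned at or before that moment. Over the random continuation of the process, define
\[
q_i(w)=\Exp\bigl[\,\mathbf 1(w\text{ escapes})\cdot2^{\theta\cdot(\text{age of $i$ at the escape})}\,\bigr].
\]
If $i$ is never abandoned and $v\in N[w]$, then $w$ escapes, because $\mu(w)=1$ after the final step.

\begin{claim}\label{cl:escape}
The average of $q_i(w)$ over $w\in Z_i$ is at most $1/10$.
\end{claim}

\begin{proof}
Choose $w\in Z_i$ uniformly, independently of the process. We regard the step into $Z_i$ as a passed test of length $T$, where $T$ is the power of two with $M\ell_i/2\le T<M\ell_i$. At that moment, (S1) shows that all vertices of $Z_i$ are light and satisfy $\mu(w)\le2^{-\lambda\ell_i}\le2^{-\Lambda T}$. The real tests of $i$ have lengths $2T,4T,\dots$, in this order.

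Suppose $w$ escapes, and let $T$ be the length of the last test of $i$ passed before the escape. Then $\ell_i\le2T/M\le T$. Let $j$ be the latest sieve entered at the time of the escape. The test of length $2T$ has not been completed earlier, so $s_{j-1}<s_i+8T$, and hence $s_{j-1}-s_{i-1}<9T$. If $j>i$, rule (A) gives $\ell_j<9MT$. So the age of $i$ at the escape is at most $10MT$, and at that moment $\mu(w)>2^{-10M^2T}$.

When the test of length $T$ was passed, $w$ was light. So either it was unsettled, which has probability at most $2^{-\eta T}$, or it had $\mu(w)\le2^{-\Lambda T}$. In the second case, the nonnegative martingale $\mu(w)$ later exceeds $2^{-10M^2T}$ with probability at most $2^{-(\Lambda-10M^2)T}=2^{-T}$. The average is therefore at most
\[
\sum_{T\ge t_0}2^{10M\theta T}\bigl(2^{-\eta T}+2^{-T}\bigr)\le\sum_{T\ge t_0}2^{1-\eta T/2}\le\frac1{10}.\qedhere
\]
\end{proof}

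\subsection{Branching}

\begin{claim}\label{cl:branch}
The graph $G$ has an independent set of size at least $2^{\theta\,\Exp S/5}$.
\end{claim}

\begin{proof}
For a complete run of the process, call sieve $i$ \emph{good} if it is never abandoned and $q_i(v)\le1/2$. Let $S_{\mathrm{good}}$ be the total length of the good sieves. Given the history up to the step into $Z_i$, the vertex $v$ is uniform in $Z_i$. So by Claim~\ref{cl:escape}, $q_i(v)>1/2$ has conditional probability at most $1/5$. With Claim~\ref{cl:total}, this gives $\Exp S_{\mathrm{good}}\ge\frac3{10}\Exp S$.

Now regard the process as a Markov chain on histories, in which each class of a partition is chosen with probability proportional to its size. Let a particle follow this chain. Whenever a particle steps into a part $Z_i$ of a sieve in $G$, it tosses a fair coin. On heads, the sieve becomes \emph{active} and the particle is replaced by $m_i=\lfloor2^{\theta\ell_i}\rfloor$ copies, which inherit its history and continue independently. A particle dies if it abandons a sieve that is active in its own history. Each surviving particle ends at a vertex $v$. \emph{Keep} it if no other surviving particle ends in $N[v]$. The kept particles end at distinct vertices, and these form an independent set.

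To count the kept particles, consider a particle with a given complete run, ending at $v$, whose coins made exactly the good sieves active. Such a particle survives. Every other particle separates from it at some good sieve $i$. If one of these survives and ends in $N[v]$, then it never abandons $i$, so the vertex $v\in Z_i$ escapes along its history.

The expected number of particles that separate at $i$ and reach a given history is at most the conditional probability of that history times $2^{\theta\cdot(\text{age of }i)}$. Summing over the histories that end with the escape of $v$, we see that the particles separating at $i$ cause such an escape with probability at most $q_i(v)\le1/2$. The families that separate at different sieves evolve independently. So our particle is kept with probability at least $\prod_{i\text{ good}}\frac12$.

A run has at most $S/t_0$ sieves in $G$, so the required coin tosses have probability at least $2^{-S/t_0}$. There are $\prod_{i\text{ good}}m_i$ ways to choose among the copies, and $m_i\ge2^{\theta\ell_i-1}$. Hence the expected number of kept particles is at least
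\[
\Exp\Bigl[2^{-S/t_0}\prod_{i\text{ good}}\frac{m_i}2\Bigr]\ge\Exp\bigl[2^{\theta S_{\mathrm{good}}-3S/t_0}\bigr]\ge2^{\theta\,\Exp S/5},
\]
by Jensen's inequality and since $t_0\ge30/\theta$.
\end{proof}

By Claim~\ref{cl:branch} and its counterpart for $G^\compl$, both $\Exp S$ and $\Exp S^\compl$ are at most $(5/\theta)\log\hom(G)$. Since $\hom(G)\ge2$, we also have $s^*\le(t_0+1)\log\hom(G)$. Claim~\ref{cl:cost} now gives $\log n\le C'\log\hom(G)$, where $C'$ depends only on $h$, $t_0$ and $C$. This proves Theorem~\ref{thm:process}.\qed

\section{Conclusions}\label{sec:concl}

We have shown that Conjecture~\ref{conj:sym} holds for all bipartite graphs. In other words, a hereditary class can fail to have the \EH property only if it contains every bipartite graph or the complement of every bipartite graph.

Our exponent is very small, since the proof uses Ramsey's theorem several times. It would be interesting to know its true dependence on $H$.

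Bipartiteness enters through Lemmas~\ref{lem:code}, \ref{lem:count} and~\ref{lem:grid}, while Theorem~\ref{thm:process} holds for arbitrary graphs. Odd cycles satisfy Conjecture~\ref{conj:sym} by~\cite{nss3}, so a natural next question is whether the conjecture holds for all triangle-free graphs, and whether sieves can be found there.

\end{document}
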